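\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{defn}{Definition}
\theoremstyle{definition}
\newtheorem{oss}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\aav}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\bg}{\mathbf{g}}
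\newcommand{\tR}{\widetilde{R}}

\begin{document}

\title{\large\textbf{TWO-PHASE NAVIER-STOKES FLOW WITH SURFACE TENSION\\
FROM A BINARY PARTICLE FLUID AT POSITIVE TEMPERATURE}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Nonlocal diffuse interface models take their free energy from statistical
mechanics, but their coupling with the fluid is postulated. Here we start from
$N$ particles of two species. Unlike particles repel each other through a Kac
potential of range $\eps$, and a momentum conserving thermostat fixes the
temperature. At every temperature below the critical one, and for
$N\geq\eps^{-3d-2}$, we prove that the empirical densities and momentum converge
to the solution of the two-phase incompressible Navier-Stokes system with surface
tension, as long as this solution is smooth. The two phases are partially mixed
and may have different densities. The coefficient in the Young-Laplace law is the
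excess free energy of a flat interface at equilibrium. The proof rests on a
calibration of the nonlocal free energy which also controls the nonlocal stress.
With the same tool we obtain the sharp interface limit of weak solutions to the
nonlocal Cahn-Hilliard-Navier-Stokes system for mobilities
$\eps^3\ll\mathsf{m}\ll1$.
\end{abstract}

\section{Introduction}

The classical model for two viscous incompressible fluids separated by an
interface $\Gamma(t)$ is
\begin{equation}\label{NS}
\begin{gathered}
\varrho\,(u_t+u\cdot\nabla u)-\nu\Delta u+\nabla\Pi=-\sigma(\dv n)\nabla\chi,\\
\dv u=0,\qquad \chi_t+u\cdot\nabla\chi=0.
\end{gathered}
\end{equation}
Here $\chi$ is the characteristic function of one phase, $n$ is its inner unit
normal, and the density $\varrho$ is constant in each phase. The right hand side
of the first equation is the Young-Laplace force. Equilibrium statistical
mechanics identifies $\sigma$ with the excess free energy of a flat interface at
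rest. One would like to prove that a moving interface, in a fluid made of
thermally agitated particles, exerts exactly this force.

Diffuse interface models lie between the two descriptions. Colli, Frigeri and
Grasselli \cite{CFG} constructed global weak solutions to the nonlocal
Cahn-Hilliard-Navier-Stokes system. For an interface of width $\eps$ it reads
\begin{equation}\label{CHNS}
\begin{gathered}
\varphi_t+v\cdot\nabla\varphi=\mathsf{m}\Delta\mu,\qquad
\eps\mu=\varphi-J_\eps*\varphi+F'(\varphi),\\
v_t+v\cdot\nabla v-\nu\Delta v+\nabla\Pi=\mu\nabla\varphi,\qquad\dv v=0.
\end{gathered}
\end{equation}
Regularity and uniqueness in two dimensions were settled in \cite{FGK,FGG}. The
nonlocal free energy is preferred to the square gradient one because, in the
absence of flow, it comes from a particle model \cite{GL}. That derivation does
not cover the capillary force.

A microscopic picture which includes the flow was proposed by Bastea, Esposito,
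Lebowitz and Marra \cite{BELM1,BELM2}. They consider two species which repel
each other through a Kac potential, and they obtain a Navier-Stokes free boundary
problem from the Vlasov-Boltzmann equations by formal expansions. On the rigorous
side, the one-phase incompressible Navier-Stokes equations have been derived from
stochastic lattice gases \cite{EMY,QY}, and motion by mean curvature from spin
systems with Kac potentials \cite{DOPT,KS}. We know of no published derivation
of \eqref{NS} from particles at positive temperature. At the continuum level,
\eqref{NS} has been obtained from local Navier-Stokes/Allen-Cahn systems (see
\cite{AFM} and references therein). For the local Cahn-Hilliard model the limit
can fail when the mobility is $\eps^k$ with $k>3$ \cite{AL}.

We keep the interaction of \cite{BELM1} and replace the collisions by a pair
thermostat, of the kind used in dissipative particle dynamics \cite{EW,JPK}.
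Particle $i\in\{1,\dots,N\}$ has a fixed species $s_i\in\{1,2\}$ and a mass
$m_i/N$ which depends only on $s_i$. It moves on the torus according to
\begin{equation}\label{part}
dx_i=v_i\,dt,\qquad
m_i\,dv_i=F_i\,dt-\sum_j\gamma_{ij}(v_i-v_j)\,dt
+\sum_{j\neq i}\sqrt{2\gamma_{ij}/\eps}\,dB_{ij}.
\end{equation}
The $B_{ij}=-B_{ji}$, $i<j$, are independent Brownian motions in $\R^d$, and
\begin{gather*}
F_i=-\frac{\beta}{\eps N}\sum_{j:\,s_j\neq s_i}\nabla J_\eps(x_i-x_j),\\
\gamma_{ij}=\frac{\gamma}{\eps^2}(p_{ij}+p_{ji}),\qquad
p_{ij}=\frac{J_\eps(x_i-x_j)}{\sum_kJ_\eps(x_i-x_k)}.
\end{gather*}
The dynamics is Galilean invariant, conserves momentum and preserves the Gibbs
measure. The parameter $\beta$ is the inverse temperature in units of the
interaction, and the species segregate for $\beta>2$. Thermal velocities are of
order $\eps^{-1/2}$, so the Mach number is of order $\eps^{1/2}$. Neither
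incompressibility nor immiscibility is built into \eqref{part}.

Our main result is that \eqref{part} converges to \eqref{NS} for every $\beta>2$.
The limits $N\to\infty$ and $\eps\to0$ are taken together, and $N$ may be a fixed
power of $1/\eps$. We also prove that the weak solutions of \cite{CFG} converge
to \eqref{NS}, with $\sigma$ given by the same variational formula.

We combine the relative entropy method \cite{Y} with the modulated interface
energy of Fischer and Hensel \cite{FH}. The obstacle, met in \cite{AL,AFM} for
local models, is that the stress of a diffuse interface is linear in the
deviation of its profile from the optimal one, while the excess energy is
quadratic. Proposition~\ref{static} isolates the linear part, which turns out to
be a weighted integral of the chemical potentials. It is a nonequilibrium form of
the equality between the mechanical \cite{KB} and the thermodynamic surface
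tension. Lemma~\ref{loceq} then removes this integral by means of the particle
dynamics. Describing fronts by their level sets is an idea of \cite{AB,CCELM},
and calibrations built from monotone fronts appear in \cite{CEF}. What we add on
the static side is the second identity of Lemma~\ref{calib}, which calibrates the
stress.

\section{Notation and functional setup}

Let $d=2,3$ and $\T=\R^d/\mathbb{Z}^d$. We denote by $\|\cdot\|$ the norm of
$L^2(\T)$. Given a radial kernel $J$, we let $J_\eps$ be the periodization of
$\eps^{-d}J(\cdot/\eps)$, and we set
\[
\bar J(t)=\int_{\R^{d-1}}J(z',t)\,dz',\qquad \iota=\int_{\R^d}z_1^2J(z)\,dz.
\]
Both models have a free energy of the form
\[
\cF_\eps(\rho_1,\rho_2)=\int_\T e,\qquad
e(x)=\frac1\eps\int_{\R^d}J(z)\,\omega\big(\rho_1(x),\rho_2(x+\eps z)\big)\,dz,
\]
where $\omega(r,q)=h(r)+h(q)+\beta rq$. The two cases are the following.
\begin{description}
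\item[(P)] For \eqref{part}, with $\beta>2$, let $a>b>0$ be determined by $a+b=1$
and $\log(a/b)=\beta(a-b)$. Put $\lambda=\log a+\beta b=\log b+\beta a$ and
\[
h(r)=r\log r-(1+\lambda)r+\tfrac12(1+\beta ab),\qquad r\geq0.
\]
\item[(CH)] For \eqref{CHNS} we take $F(r)=\frac\alpha4(1-r^2)^2$ with
$0<\alpha<1$, so that the assumptions of \cite{CFG} hold. Put $\beta=\frac12$,
$a=-b=1$ and $h(r)=\frac14r^2+\frac12F(r)$. Then $\cF_\eps(\varphi,-\varphi)$ is
the nonlocal energy of \cite{CFG}.
\end{description}
We shall use the functions
\begin{gather*}
R(y)=(h')^{-1}(-\beta y),\qquad H(r|r')=h(r)-h(r')-h'(r')(r-r'),\\
\Psi(r)=\min(|r|,r^2),\qquad D(r)=\min(1,|r-a|,|r-b|),
\end{gather*}
and we write $\hat r$ for the projection of $r$ on $[b,a]$. In both cases $h''>0$,
the function $\omega$ vanishes at the wells $(a,b)$ and $(b,a)$, and
\begin{equation}\label{wells}
\beta^2<h''(a)h''(b),\qquad
\omega(r,q)\gtrsim\Psi\big(\operatorname{dist}((r,q),\text{wells})\big)+H(r|\hat r).
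\end{equation}
This is clear in case (CH). In case (P) we have $R(r)=e^{\lambda-\beta r}$, and
$W(r)=\min_q\omega(r,q)$ satisfies $rW''(r)=1-\beta^2rR(r)$. Hence $W'$ has at
most three zeros, counted with multiplicity. They are $b$, $a$ and the fixed point
of $R$, which lies between them. Since $W'(0^+)=-\infty$, the points $a$ and $b$
are the only minima and are nondegenerate. Together with $W(r)\sim r\log r$ at
infinity, this gives \eqref{wells}.

The surface tension is
\begin{equation}\label{sigma}
\sigma=\inf\iint_{\R^2}\bar J(t)\,\omega\big(P_1(y),P_2(y+t)\big)\,dy\,dt,
\end{equation}
where $P_1$ is nondecreasing from $b$ to $a$ and $P_2$ is nonincreasing from $a$
to $b$.

We write $f\lesssim g$ for $f\leq Cg$, and $f\asymp g$ if also $g\lesssim f$. The
constant $C$ does not depend on $\eps$, $N$, $t$, nor on the auxiliary parameters
$L$, $A$, $\delta$, whereas $C_L$ may depend on $L$. The symbol $o(1)$ stands for
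a quantity which vanishes as $\eps\to0$, uniformly in time, the auxiliary
parameters being fixed. Finally, $K$ is a smooth even probability density
supported in the unit ball, rescaled to the ball of radius $L\eps$.

\section{Main results}

Our assumptions are the following.
\begin{description}
\item[(H1)] $J\in C^\infty(\R^d)$ is radial, $\int J=1$, and for some $\kappa>d+3$
\[
J(z)\asymp(1+|z|)^{-\kappa},\qquad|\nabla^kJ(z)|\lesssim(1+|z|)^{-\kappa-k},\quad k=1,2.
\]
\item[(H2)] $(u,\Pi,\chi)$ is a classical solution to \eqref{NS} on
$\T\times[0,T]$, with $\sigma$ given by \eqref{sigma}. That is, $\Gamma(t)$ is a
smoothly evolving closed embedded hypersurface, $u$ is continuous, and $u,\Pi$ are
smooth up to $\Gamma$ on either side (cf. \cite{PS} for the local theory).
\item[(H3)] $\beta>2$, $\gamma>0$, the mass parameters $M_1,M_2$ of the two species
are positive, $m_i=M_{s_i}$, and $N\geq\eps^{-3d-2}$. The coefficients in
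\eqref{NS} are $\nu=\gamma\iota$ and $\varrho=M_1\rho_1^*+M_2\rho_2^*$, where
\[
\rho_1^*=b+(a-b)\chi,\qquad\rho_2^*=a-(a-b)\chi.
\]
\end{description}

Let $\pi_s=N^{-1}\sum_{i:\,s_i=s}\delta_{x_i}$. On the space of the
$(s_i,x_i,v_i)$ we use the product reference measure which is the counting measure
in $s_i$, the Lebesgue measure in $x_i$, and the centered Gaussian of covariance
$(\eps m_i)^{-1}\mathrm{Id}$ in $v_i$. If $f$ is the density of the law at time
$t$, the free energy of the particle system is
\[
\cH(t)=\frac1\eps\Big(\frac1N\E\log f
+\beta\,\E\iint J_\eps(x-y)\,d\pi_1(x)\,d\pi_2(y)-\lambda+\beta ab\Big).
\]

\begin{defn}\label{def}
The particle system follows $(u,\chi)$ at time $t$ if, as $\eps\to0$, for every
$\phi\in C(\T)$ and $s=1,2$,
\begin{gather*}
\E\Big|\int\phi\,d\pi_s-\int\phi\rho_s^*\Big|\to0,\qquad
\E\Big|\frac1N\sum_im_iv_i\phi(x_i)-\int\varrho u\phi\Big|\to0,\\
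\cH(t)\to\frac12\int\varrho|u|^2+\sigma|\Gamma(t)|.
\end{gather*}
\end{defn}

\begin{thm}\label{thm1}
Assume (H1)--(H3). If the particle system \eqref{part} follows $(u,\chi)$ at time
zero, then it follows $(u,\chi)$ at every $t\in[0,T]$, and the three limits are
uniform in $t$.
\end{thm}

\begin{oss}
Admissible initial laws always exist. Let $P$ be the minimizer of
Lemma~\ref{prof}, and let $d_0$ be the signed distance from $\Gamma(0)$, positive
where $\chi=1$. Draw the $(s_i,x_i)$ independently with density proportional to
$P_s(d_0(x)/\eps)$, and let $v_i$ be Gaussian with mean $u(x_i,0)$ and covariance
$(\eps m_i)^{-1}\mathrm{Id}$. The normalization factor is $1+O(\eps)$, so that
\[
\cH(0)=\frac12\int\varrho|u(0)|^2+\cF_\eps(P(d_0/\eps))+o(1).
\]
For this pair $\eps e\lesssim(1+|d_0|/\eps)^{-3}$. The coarea formula and dominated
convergence then give $\cF_\eps(P(d_0/\eps))\to\sigma|\Gamma(0)|$.
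\end{oss}

\begin{oss}
In \eqref{part} the viscosity comes from the thermostat, which conserves neither
energy nor angular momentum, and it is the same in both phases. The
Vlasov-Boltzmann problem of \cite{BELM2} is therefore not covered. The power tails
in (H1) are used in an essential way. We do not claim that the exponent $3d+2$ is
optimal.
\end{oss}

For system \eqref{CHNS} we consider weak solutions in the sense of
\cite[Definition~1]{CFG}, with periodic boundary conditions. We require the energy
inequality of \cite[Theorem~1]{CFG}, namely, for almost every $t$,
\begin{equation}\label{ei}
\Big[\tfrac12\|v\|^2+\cF_\eps(\varphi,-\varphi)\Big]_0^t
+\int_0^t\big(\nu\|\nabla v\|^2+\mathsf{m}\|\nabla\mu\|^2\big)\leq0.
\end{equation}

\begin{thm}\label{thm2}
Assume (H1) and (H2) in case (CH), with $\varrho=1$ and $\nu>0$. Let
$\mathsf{m}\to0$ and $\eps^3/\mathsf{m}\to0$, and let $(v,\varphi)$ be weak
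solutions to \eqref{CHNS} satisfying \eqref{ei}. If
\[
\|v-u\|+\|\varphi-(2\chi-1)\|_{L^1}+\big|\cF_\eps(\varphi,-\varphi)-\sigma|\Gamma|\big|
\]
tends to zero at $t=0$, then it tends to zero in $L^\infty(0,T)$.
\end{thm}

\section{The free energy and its stress}

This section covers (P) and (CH) together.

\subsection{The optimal profile and the calibration}

Let $\bar\kappa=\kappa-d+1$. Then $\bar J\asymp(1+|t|)^{-\bar\kappa}$ and
$(1+|t|)|\bar J'|\lesssim\bar J$.

\begin{lem}\label{prof}
The infimum \eqref{sigma} is attained by a pair $P$ of class $C^2$ such that, for
$s=1,2$,
\[
h'(P_s)+\beta\bar J*P_{3-s}=0,\qquad|P_s'|\asymp\bar J,\qquad|tP_s''(t)|\lesssim|P_s'(t)|.
\]
\end{lem}

\begin{proof}
Translate a minimizing sequence so that $P_1$ crosses $(a+b)/2$ at the origin.
Helly's theorem and Fatou's lemma give a monotone pair with energy at most
$\sigma$. Its limits at $\pm\infty$ are wells, and the normalization shows that
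they are the right ones. Replacing $P_s$ by $R(\bar J*P_{3-s})$ preserves
admissibility and lowers the energy by $\int H(P_s|R(\bar J*P_{3-s}))$. This
integral must vanish, which is the equation. Consequently
$h''(P_s)|P_s'|=\beta\bar J*|P_{3-s}'|\gtrsim\bar J$.

We claim that bounded functions $y_s\geq0$ satisfying
\begin{equation}\label{claim}
h''(P_s)\,y_s\leq\beta\bar J*y_{3-s}+C\bar J,\qquad s=1,2,
\end{equation}
obey $y_s\lesssim\bar J$. Put $y=\max_sh''(P_s)^{1/2}y_s$. By the first inequality
in \eqref{wells}, there are $k_0<1$ and an arbitrarily large $t_0$ such that
\[
y\leq j*y+C\bar J,\qquad j=k_0\bar J+C_0\bar J\,\one_{|t|>t_0},
\]
where $C_0$ does not depend on $t_0$. We fix $t_0$ so that $\int j<1$. Let
$y_\delta(t)=(1+\delta|t|)^{-\bar\kappa}$, and split
$\int j(t')y_\delta(t-t')\,dt'/y_\delta(t)$ into three parts. The range
$|t'|\leq\delta^{-1/2}$ contributes at most $\int j+O(\delta^{1/2})$. In the range
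$\delta^{-1/2}<|t'|\leq(1+\delta|t|)/(2\delta)$ the ratio of the $y_\delta$ is
bounded and the mass of $j$ is small. In the remaining range
$j(t')\lesssim\delta^{\bar\kappa}y_\delta(t)$, while
$\int y_\delta\lesssim1/\delta$. Thus $j*y_\delta\leq k_1y_\delta$ with $k_1<1$ for
a small $\delta$, and the claim follows by iteration.

The claim gives $|P_s'|\lesssim\bar J$. Then
$|P_s''|\lesssim|P_s'|^2+|\bar J'|*|P_{3-s}'|\lesssim\bar J$, so $tP_s''$ is
bounded. Differentiate the equation twice and use
$t(\bar J*P'')=\bar J*(tP'')+(t\bar J)'*P'$. We find that $y_s=|tP_s''|$ also
satisfies \eqref{claim}.
\end{proof}

Let $X_s$ be the inverse function of $P_s$. Define $g_s(P_s(t))=tP_s'(t)$, and
$g_s=0$ outside $(b,a)$. Since $g_s'(P_s)=1+tP_s''/P_s'$, the functions $g_s$ are
Lipschitz. On the square $(b,a)^2$, with variables $(r',q')$, we set
\[
\tau=X_2(q')-X_1(r'),\qquad\bg=(g_1(r'),g_2(q')),\qquad\text{so that}\quad\bg\cdot\nabla\tau=\tau.
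\]
Integration over the square is denoted by $\int_\square$. Given $(r,q)$, let
\[
I_1=\one_{r'<r},\qquad I_2=\one_{q'<q},\qquad I=I_1+I_2-1.
\]
We also put $k(t)=\int_{-\infty}^t\bar J$ and
$\ell(t)=-\int_{-\infty}^tt'\bar J(t')\,dt'$.

\begin{lem}\label{calib}
For every $t\in\R$ there is a function $\omega_t(r,q)\gtrsim H(r|\hat r)$ such that
\begin{align}
\omega(r,q)&=\omega_t(r,q)+\beta\int_\square I\,\big(\one_{t<\tau}-k(\tau)\big),\label{cal1}\\
(\bg\cdot\nabla\omega)(r,q)&=O(\omega_t(r,q))
+\beta\int_\square I\,\Big(\big(\one_{t<\tau}-k(\tau)\big)\dv\bg-\tau\bar J(\tau)\Big),\label{cal2}
\end{align}
with constants independent of $t$. Moreover
\begin{equation}\label{sig2}
\sigma=\beta\int_\square\ell(\tau),\qquad
\int_\square\ell(\tau)\dv\bg=\int_\square\tau^2\bar J(\tau).
\end{equation}
\end{lem}

\begin{proof}
Assume first $r,q\in[b,a]$. We have $P_2(y)=b+\int_b^a\one_{y<X_2(q')}\,dq'$, so the
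equation for $P_1$ becomes
\[
h'(r)+\beta b=-\beta\int_b^ak(\tau(r,q'))\,dq'.
\]
The equation for $P_2$ is transformed in the same way. It follows that
\[
\omega(r,q)=\beta\int_\square\big(I_1I_2-I\,k(\tau)\big),
\]
because both sides have the same gradient and vanish at $(a,b)$. Next,
\[
g_1(r)\,\partial_r\omega=\beta\int_\square\big(g_1'\,I_1I_2-I_1\,\partial_{r'}(g_1k(\tau))\big).
\]
In the last term $I_1$ may be replaced by $I$, since $g_1$ vanishes at $a$ and $b$.
Adding the analogous identity in $q$ we get
\[
\bg\cdot\nabla\omega=\beta\int_\square\Big(\big(I_1I_2-I\,k(\tau)\big)\dv\bg-I\,\tau\bar J(\tau)\Big).
\]
Now observe that
\[
I_1I_2-I\one_{t<\tau}=I_1I_2\one_{\tau\leq t}+(1-I_1)(1-I_2)\one_{t<\tau}\geq0.
\]
We define $\omega_t$ as $\beta$ times the integral of this expression. Since
$\dv\bg$ is bounded, \eqref{cal1} and \eqref{cal2} follow.

For general $(r,q)$ we put $\omega_t(r,q)=\omega_t(\hat r,\hat q)+\Omega$, where
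\begin{align*}
\Omega=\omega(r,q)-\omega(\hat r,\hat q)={}&H(r|\hat r)+H(q|\hat q)+\beta(r-\hat r)(q-\hat q)\\
&+(r-\hat r)\,\partial_r\omega(\hat r,\hat q)+(q-\hat q)\,\partial_q\omega(\hat r,\hat q).
\end{align*}
We have $\partial_r\omega(a,\hat q)=\beta(\hat q-b)$ and
$\partial_r\omega(b,\hat q)=\beta(\hat q-a)$. So the last two terms are
nonnegative, and they control $|g_2(q)(r-\hat r)|+|g_1(r)(q-\hat q)|$. This sum
bounds the change of $\bg\cdot\nabla\omega$ under the projection. The third term is
negative only when $(\hat r,\hat q)$ is a well. In that case $\bg=0$ and
$\Omega=\omega(r,q)$, and we use \eqref{wells}. In particular
\begin{equation}\label{trunc}
\omega(r,q)-\omega(\hat r,\hat q)\gtrsim H(r|\hat r).
\end{equation}

At $(r,q)=(P_1(y),P_2(y+t))$ we have $\omega_t=0$ and $\int I\,dy=\tau-t$.
Integrating \eqref{cal1} against $\bar J(t)\,dy\,dt$ gives the formula for
$\sigma$. The second formula in \eqref{sig2} is an integration by parts.
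\end{proof}

\subsection{Fields attached to the limit flow}

Let $D_t=\partial_t+u\cdot\nabla$, and let $S$ be the symmetric part of $\nabla u$.
Incompressibility and the balance of tangential stress make $\nabla u$ continuous
across $\Gamma$, so $u\in C^{1,1}(\T\times[0,T])$. Let $\vartheta$ solve
$D_t\vartheta=0$, with a smooth initial datum which has the sign of $d_0$ and
equals $d_0$ near $\Gamma(0)$. Then $\vartheta\in C^{1,1}$ is smooth on either side
of $\Gamma$, and $|\vartheta|\asymp\operatorname{dist}(\cdot,\Gamma(t))$. Let
$\eta\in[0,1]$ be a smooth function of $\vartheta$, equal to one near $\Gamma$ and
supported where $\nabla\vartheta\neq0$. With $n=\nabla\vartheta/|\nabla\vartheta|$
we set
\begin{gather*}
\xi=\eta n,\qquad\zeta=\eta\,n\cdot Sn,\qquad\Xi=\eta\big(2Sn-(n\cdot Sn)n\big),\\
\psi=\sigma\dv\xi-\vartheta,\qquad Q=\Pi+\chi\psi.
\end{gather*}
These fields are Lipschitz. Indeed, the two traces of $\dv n$ on $\Gamma$ coincide,
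and the jump of $\Pi$ is $-\sigma\dv n$. From
$D_t\nabla\vartheta=-(\nabla u)^T\nabla\vartheta$ we get
$D_t\xi-\xi\cdot\nabla u=-\Xi$. Taking the divergence, and rewriting \eqref{NS}, we
obtain
\begin{equation}\label{geo}
D_t\psi=-\sigma\dv\Xi,\qquad\varrho D_tu-\nu\Delta u+\nabla Q=\chi\nabla\psi.
\end{equation}
We shall need the following inequality (cf. \cite{FH}), valid for $|\phi|\leq1$:
\begin{equation}\label{trace}
\int|\phi|\,|y|\lesssim\Big(\int|\phi|\,|\vartheta|\Big)^{1/2}\|y\|_{H^1}.
\end{equation}
Away from $\Gamma$ it is the Cauchy-Schwarz inequality. On each normal segment one
uses $(\int|\phi|\,ds)^2\leq4\int|\phi||s|\,ds$ and the one-dimensional embedding
$H^1\subset L^\infty$.

\subsection{The stress estimate}

Fix a smooth $\Phi:\R\to[0,1]$, equal to one on a neighborhood of $(-\infty,b]$ and
to zero on a neighborhood of $[a,\infty)$. To a pair $(\rho_1,\rho_2)$ we associate
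the phase indicator $c=\Phi(J_\eps*\rho_2)$. It satisfies
\begin{equation}\label{comp}
\int\Big(\Psi\big(\rho_1-b-(a-b)c\big)+\Psi\big(\rho_2-a+(a-b)c\big)
+c(1-c)+\eps|\nabla c|\Big)\lesssim\eps\cF_\eps.
\end{equation}
Indeed, $\omega(\rho_1,J_\eps*\rho_2)\leq\eps e$ by Jensen's inequality. By
\eqref{wells} and $|\nabla J_\eps|\lesssim J_\eps/\eps$, this bounds the first,
third and fourth terms pointwise. (In case (CH), on the set where $\nabla c\neq0$,
we use $|\nabla J_\eps*\rho_2|\lesssim\eps^{-1}J_\eps*|\rho_2|\lesssim\eps^{-1}(1+\eps e)$.)
For the second term we combine the first one with
$\Psi(\rho_1(x)+\rho_2(y)-a-b)\lesssim\omega(\rho_1(x),\rho_2(y))$ and
$\iint J_\eps(x-y)|c(x)-c(y)|\lesssim\eps\|\nabla c\|_{L^1}$.

\begin{prop}\label{static}
Let $(\rho_1,\rho_2)$ be a random pair with $\E\cF_\eps\leq C$. In case (P) assume
also $\int(\rho_1+\rho_2)=1$. Set $R_s=R(J_\eps*\rho_{3-s})$,
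$\mu_s=h'(\rho_s)+\beta J_\eps*\rho_{3-s}$ and
\begin{gather*}
\cX=\E\Big(\cF_\eps+\sigma\int c\dv\xi\Big),\qquad
\Lambda=\frac1\eps\sum_s\E\int\zeta\,g_s(\rho_s)\,\mu_s,\\
\cS=\frac\beta\eps\,\E\iint\nabla J_\eps(x-y)\cdot\big(u(x)-u(y)\big)\rho_1(x)\rho_2(y).
\end{gather*}
Then $\cX\geq-o(1)$ and, for $s=1,2$ and $L$ large,
\begin{align}
\eps^{-1}\E\int\big(H(\rho_s|R_s)+H(\rho_s|\hat\rho_s)\big)&\leq C\cX+o(1),\label{S1}\\
\eps^{-1}\E\|K*D(\rho_s)\|^2&\leq C\cX+CL^{-1/7}+o(1),\label{S2}\\
\Big|\cS+\sigma\,\E\int\Xi\cdot\nabla c+\Lambda\Big|&\leq C\cX+o(1).\label{S3}
\end{align}
\end{prop}

\begin{proof}
By \eqref{comp}, exchanging the species and replacing $\xi$ by $-\xi$ changes $\cX$
by $o(1)$. So it suffices to prove \eqref{S1} and \eqref{S2} for $s=1$. Throughout
the proof, $\omega$, $\omega_t$ and $I$ are evaluated at
$(\rho_1(x),\rho_2(x+\eps z))$.

\emph{Null Lagrangians.} Let $\Theta(x,z,r',q')$ satisfy $|\Theta|\lesssim J(z)$ and
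$\int\Theta\,dz=0$. Put $\bar\Theta=\int_b^a\Theta\,dr'$, and assume that
$|\nabla_x\bar\Theta|\leq A_\Theta(x)(1+|z|)J(z)$. Define
\[
\cN_\Theta(x)=\frac1\eps\int_{\R^d}\int_\square\Theta\,I\,dz
=\frac1\eps\int_{\R^d}\int_b^a\bar\Theta\,\one_{q'<\rho_2(x+\eps z)}\,dq'\,dz.
\]
This function does not depend on $\rho_1$. For bounded $\phi$ we have, omitting the
variable $q'$,
\[
\iint\bar\Theta(x,z)\phi(x+\eps z)=\iint\big(\bar\Theta(y-\eps z,z)-\bar\Theta(y,z)\big)\phi(y).
\]
Hence
\begin{equation}\label{N1}
\Big|\int\cN_\Theta\Big|\lesssim\|A_\Theta\|_{L^1}.
\end{equation}
Suppose now that $A_\Theta\leq C$. We apply the same identity to
$\phi=\one_{q'<\rho_2}-(1-c)$, whose expected $L^1$ norm is $o(1)$ by \eqref{comp}.
In the remaining term we may replace $1-c(x+\eps z)$ by
$c(x)-c(x+\eps z)=-\eps\int_0^1z\cdot\nabla c(x+s\eps z)\,ds$. Since $J$ has three
finite moments, we get
\begin{equation}\label{N2}
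\E\int\cN_\Theta=\E\int\nabla c\cdot\Big(-\int_{\R^d}\int_\square z\,\Theta\,dz\Big)+o(1).
\end{equation}
The kernels used below depend on $x$ through Lipschitz factors and through
$\one_{z\cdot n(x)<\tau}$. They satisfy the condition on $\bar\Theta$ because $P_1'$
is bounded.

\emph{Proof of \eqref{S1}.} Take
$\Theta_0=\beta\eta J(z)(\one_{z\cdot n<\tau}-k(\tau))$. By \eqref{sig2},
$-\int\!\int_\square z\Theta_0=\sigma\xi$. From \eqref{cal1} with $t=z\cdot n(x)$ and
from \eqref{N2} we obtain
\begin{equation}\label{exc}
\tilde e:=e-\cN_{\Theta_0}=(1-\eta)e+\frac\eta\eps\int J\,\omega_{z\cdot n}\,dz\geq0,
\qquad\E\int\tilde e=\cX+o(1).
\end{equation}
In particular $\eps\tilde e\gtrsim H(\rho_1|\hat\rho_1)$. Replacing $\rho_1$ by $R_1$
lowers $e$ by $H(\rho_1|R_1)/\eps$, leaves $\cN_{\Theta_0}$ unchanged, and keeps
$\tilde e$ nonnegative. Hence $\eps\tilde e\geq H(\rho_1|R_1)$ as well.

\emph{Proof of \eqref{S2}.} Let $\delta$ be small. Let $\mathcal T$ be the affine map
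sending $b+\delta h''(b)^{-1/2}$ to $b$ and $a-\delta h''(a)^{-1/2}$ to $a$, followed
by the projection on $[b,a]$. We claim that
\begin{equation}\label{push}
\omega(\mathcal Tr,\mathcal Tq)\leq(1+C\delta)\,\omega(r,q)-C^{-1}\min(D(r),\delta)^2.
\end{equation}
By \eqref{trunc} we may assume $r,q\in[b,a]$. Outside a fixed neighborhood of the
wells the claim holds because $\mathcal T$ moves points by $O(\delta)$. Near $(a,b)$
write $r=a-xh''(a)^{-1/2}$ and $q=b+yh''(b)^{-1/2}$. The quadratic part of $\omega$
is
\[
\tfrac12k_0(x-y)^2+\tfrac12(1-k_0)(x^2+y^2),\qquad k_0=\beta\,(h''(a)h''(b))^{-1/2}<1.
\]
Up to a common factor $1+O(\delta)$, $\mathcal T$ acts by
$(x,y)\mapsto((x-\delta)^+,(y-\delta)^+)$. This map does not increase $|x-y|$ or $y$,
and it lowers $x^2$ by at least $\min(x,\delta)^2$. The cubic remainder changes by
$O(\delta(x^2+y^2))$. The other well is symmetric, so \eqref{push} is proved.

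Formula \eqref{N2} holds for $(\mathcal T\rho_1,\mathcal T\rho_2)$ with the same $c$,
because $\mathcal T$ is Lipschitz and fixes $a$ and $b$. So \eqref{exc} for this
pair and \eqref{push} give, with $D=D(\rho_1)$,
\[
\eps^{-1}\E\|\min(D,\delta)\|^2\leq C\cX+C\delta+o(1).
\]
Next let $B=K*K*D$ and $\eta_1=\min(1,(\delta^{-2}B-1)^+)$. We have
$D^2\lesssim\eps e$, $|\nabla B|\lesssim(L\eps)^{-1}$ and
$|\{B\geq\delta^2\}|\lesssim\delta^{-4}\eps\cF_\eps$. Thus
$\|\eta_1\|_{W^{1,1}}\lesssim\delta^{-6}L^{-1}\cF_\eps$ once $L\eps\leq1$. By
\eqref{exc}, and by \eqref{N1} applied to $\eta_1\Theta_0$,
\[
\eps^{-1}\E\int\eta_1D^2\lesssim\E\int\eta_1e\leq\cX+C\delta^{-6}L^{-1}+o(1).
\]
Finally, distinguishing the sets $\{\eta_1=1\}$, $\{D\leq\delta\}$ and the rest,
\[
\|K*D\|^2=\int DB\leq\big(\|\eta_1^{1/2}D\|+\|\min(D,\delta)\|\big)\|K*D\|+2\delta\|D\|^2.
\]
The choice $\delta=L^{-1/7}$ gives \eqref{S2}.

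\emph{Proof of \eqref{S3}.} We first note that
\begin{equation}\label{tail}
\eps^{-1}\E\iint J(z)\min(1,\eps|z|)\,\omega\,dz\,dx=o(1).
\end{equation}
The range $\eps|z|\leq\delta$ contributes $O(\delta)$. On the complement the
periodized kernel is $O(\eps^{\kappa-d})$ for fixed $\delta$, while
$\iint\omega(\rho_1(x),\rho_2(y))\,dx\,dy\lesssim1+\eps\cF_\eps$.

Since $\dv u=0$, the kernel in $\cS$ has zero integral in $x$ and in $y$. So
$\beta\rho_1(x)\rho_2(y)$ may be replaced by $\omega(\rho_1(x),\rho_2(y))$. Set
$J^S(z)=-z\cdot S\nabla J(z)=-\dv_z(JSz)$, and note that $|J^S|\lesssim J$. Taylor's
formula and \eqref{tail} give
\[
-\cS=\eps^{-1}\E\iint J^S\omega+o(1),\qquad
\Lambda=\eps^{-1}\E\iint\zeta(x)J(z)\,\bg\cdot\nabla\omega+o(1).
\]
For the second formula we used $|g_2\,\partial_q\omega|\lesssim\omega$ in order to
replace $\zeta(x+\eps z)$ by $\zeta(x)$. By \eqref{cal1}, \eqref{cal2} and
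\eqref{exc},
\[
\frac1\eps\int\big(J^S\omega-\zeta J\,\bg\cdot\nabla\omega\big)\,dz=\cN_{\Theta_1}+O(\tilde e),
\]
where
\[
\Theta_1=\beta\big(\eta J^S-\zeta J\dv\bg\big)\big(\one_{z\cdot n<\tau}-k(\tau)\big)
+\beta\zeta J\,\tau\bar J(\tau).
\]
Because $J$ is radial, $\int_{\R^{d-1}}z_1^2J(z',t)\,dz'=\ell(t)$; both sides have
derivative $-t\bar J$. The divergence theorem then yields
\begin{gather*}
\int_{z\cdot n<\tau}J^S=-(n\cdot Sn)\,\tau\bar J(\tau),\qquad
\int_{z\cdot n<\tau}zJ=-\ell(\tau)\,n,\\
-\int_{z\cdot n<\tau}zJ^S=(n\cdot Sn)\,\tau^2\bar J(\tau)\,n+\ell(\tau)\big(2Sn-(n\cdot Sn)n\big).
\end{gather*}
The first identity and $\int J^S=0$ show that $\int\Theta_1\,dz=0$. The other two,
together with \eqref{sig2}, show that $-\int\!\int_\square z\Theta_1=\sigma\Xi$. Now
\eqref{S3} follows from \eqref{N2}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

We write $\mathbf{x}=(s_i,x_i)_i$ and
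\[
\av{a_i}=\frac1N\,\E\sum_ia_i,\qquad\aav{a_{ij}}=\frac1N\,\E\sum_{i,j}p_{ij}a_{ij}.
\]
We also set $w_i=v_i-u(x_i)$ and $u_{ij}=u(x_i)-u(x_j)$. Let $z_{ij}$ be $\eps^{-1}$
times the distance between $x_i$ and $x_j$. Divide $\T$ into cubes of side
comparable to $\eps$. In each of them
$\sum_i(\sum_kJ_\eps(x_i-x_k))^{-1}\lesssim\eps^d$. Therefore
\begin{equation}\label{schur}
\sum_jp_{ij}=1,\qquad\sum_ip_{ij}(1+z_{ij})^3\lesssim1,\qquad\sum_{i,j}p_{ij}^2\lesssim\eps^{-d}.
\end{equation}

\subsection{Entropy estimates and coarse graining}

Let $\nabla_{ij}=m_i^{-1}\nabla_{v_i}-m_j^{-1}\nabla_{v_j}$. The generator of
\eqref{part} is the sum of a Hamiltonian vector field and of
$\sum_{i<j}\gamma_{ij}(\eps^{-1}\nabla_{ij}-(v_i-v_j))\cdot\nabla_{ij}$. Up to an
additive constant, $\eps N\cH$ is the relative entropy with respect to the invariant
Gibbs measure. With $Y_{ij}=\eps^{-1}\nabla_{ij}\log f$, the usual entropy inequality
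reads
\begin{equation}\label{ent}
\cH(t)+\int_0^t\cD\leq\cH(0),\qquad\cD=\gamma\eps^{-2}\aav{|Y_{ij}|^2}.
\end{equation}
For vector fields $U$ which are affine in the velocities, Gaussian integration by
parts gives
\begin{equation}\label{ibp}
\E\big[(v_i-v_j)\cdot U\big]=\E\big[Y_{ij}\cdot U+\eps^{-1}\nabla_{ij}\cdot U\big].
\end{equation}

Split $\cH=\cH_0+\cK_0$. Here $\eps N\cK_0$ is the expected relative entropy of the
law of the velocities, given $\mathbf{x}$, with respect to the reference Gaussian,
and $\cH_0$ depends only on the law of $\mathbf{x}$. Centering the Gaussian at
$(u(x_i))_i$ turns $\cK_0$ into
\[
\cK=\cK_0+\av{m_i(\tfrac12|u(x_i)|^2-v_i\cdot u(x_i))}\geq0.
\]

Divide $\T$ into equal cubic cells with side in $[\eps^3/2,\eps^3]$. Let $\rho_s$ be
the density obtained by averaging $\pi_s$ on each cell, and let
$\rho=\rho_1+\rho_2$. The configurations with given $(\rho_1,\rho_2)$ have measure at
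most $\exp(-N\int\sum_s\rho_s\log\rho_s)$, and there are at most
$(N+1)^{C\eps^{-3d}}$ such pairs. Hence the entropy of $\mathbf{x}$, divided by $N$,
is at least $\E\int\sum_s\rho_s\log\rho_s-o(\eps)$. Moving points within cells
changes $J_\eps$ by a factor $e^{O(\eps^2)}$, and the expected interaction
$\E\iint J_\eps\,d\pi_1d\pi_2$ is bounded by \eqref{ent}. It follows that
\begin{equation}\label{apriori}
\E\cF_\eps(\rho_1,\rho_2)\leq\cH_0+o(1),\qquad\E\cF_\eps+\cK_0+\int_0^T\cD\leq C.
\end{equation}
Proposition~\ref{static} thus applies. By \eqref{comp},
\begin{equation}\label{one}
\E\|\rho-1\|_{L^1}=o(1),\qquad\E\,|\{\rho<1/2\}|\lesssim\eps.
\end{equation}

We apply the variational inequality for the relative entropy conditionally on
$\mathbf{x}$. Let $\bar w_i=\E[w_i|\mathbf{x}]$, and let $k_i\in[0,1]$ be functions of
$\mathbf{x}$. Then
\begin{equation}\label{gauss}
\av{|\bar w_i|^2}\lesssim\cK\lesssim1,\qquad\eps\av{k_i|v_i|^2}\lesssim\av{k_i}+\eps.
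\end{equation}
In particular $\av{|v_i|^2}\lesssim1/\eps$. The relative dissipation
\[
\cD_u=\gamma\eps^{-2}\aav{|Y_{ij}-u_{ij}|^2}
\]
is bounded in $L^1(0,T)$ by \eqref{schur}. By \eqref{ibp} and Jensen's inequality,
$\aav{|\bar w_i-\bar w_j|^2}\lesssim\eps^2\cD_u$. In the remaining steps, an $o(1)$
in an estimate at a single time may also denote a function which tends to zero in
$L^1(0,T)$.

\subsection{Local equilibrium in the interface}

\begin{lem}\label{loceq}
For $L$ large and $t\in[0,T]$,
\[
\Big|\int_0^t\Lambda\Big|\leq C\int_0^t\cX+CL^{-1/7}+o(1).
\]
\end{lem}

\begin{proof}
We treat the term $\Lambda_1$ of the first species; the other one is analogous. Here
$\mu_1=\log(\rho_1/R_1)$. For $r\geq0$ and $0<r'\leq e^\lambda$ we have
\[
\big|g_1(r)\log(r/r')-g_1(r')(r/r'-1)\big|+\Psi(r-r')\lesssim H(r|r').
\]
When $r,r'\in[b/2,2e^\lambda]$ this is Taylor's formula. Otherwise the first term
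vanishes, or exactly one of $g_1(r)$, $g_1(r')$ is nonzero and $r/r'\notin(1/2,2)$.

Let $\tR=R(J_\eps*\pi_2)$. Then $|\tR-R_1|\lesssim\eps^2$ and
$|\nabla\tR|\lesssim1/\eps$. Call \emph{admissible} an error bounded by
$C\cX+CL^{-1/7}+o(1)$. We have $D(\tR)\lesssim D(\rho_1)+\min(1,|\rho_1-\tR|)$, so by
\eqref{S1} and \eqref{S2} the quantity
\begin{equation}\label{adm}
\eps^{-1}\E\Big(\int\Psi(\rho_1-\tR)+\|K*D(\tR)\|^2\Big)
\end{equation}
is admissible. Moreover $\E\|D(\tR)\|^2\lesssim\eps$. Up to an admissible error,
\[
\Lambda_1=\eps^{-1}\E\int(\rho_1/\tR-1)\,\zeta g_1(\tR).
\]

Let $\Upsilon$ be a cut-off equal to one on $[0,e^\lambda+2]$ and to zero beyond
$e^\lambda+3$, and set
\[
Z=\frac{\zeta\,g_1(\tR)\,\Upsilon(J_\eps*\pi_1)}{\max(K*\tR,\,b/2)}.
\]
The difference $\zeta g_1(\tR)-Z\,K*\tR$ vanishes unless $\tR\in[b,a]$. It is bounded
by a multiple of $K*D(\tR)+\one_{\{J_\eps*\pi_1>e^\lambda+2\}}$. On the last set
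$J_\eps*\Psi(\rho_1-\tR)\gtrsim1$, so its measure is at most $C\int\Psi(\rho_1-\tR)$.
Note also that $|K*Z|\lesssim K*D(\tR)$, and that
$\int|\rho_1-\tR|\,|\phi|\lesssim\int\Psi(\rho_1-\tR)+\|\phi\|^2$ for bounded $\phi$.
By \eqref{adm} we may therefore replace $\zeta g_1(\tR)$ by $Z\,K*\tR$, and discard
the last term in
\[
\int(\rho_1/\tR-1)\,Z\,K*\tR=\int\frac{\rho_1}{\tR}\big(Z\,K*\tR-\tR\,K*Z\big)+\int(\rho_1-\tR)\,K*Z.
\]
Now $Z\,K*\tR-\tR\,K*Z=\dv V$, where
\[
V(x)=\int K(y)\,y\int_0^1Z(x-(1-s)y)\,\tR(x+sy)\,ds\,dy.
\]
Since $|\nabla\log J_\eps|\lesssim1/\eps$, within distance $L\eps$ from the support of
$Z$ we have
\begin{equation}\label{harn}
J_\eps*(\pi_1+\pi_2)+1/\tR\leq C_L.
\end{equation}
Thus $\dv V/\tR$ has Lipschitz constant at most $C_L/\eps$, and $\rho_1$ may be
replaced by $\pi_1$ with an error $C_L\eps$. Put $U=V/\tR$, and recall that
$F_i=\eps^{-1}\nabla\log\tR(x_i)$ if $s_i=1$. We have shown that, up to an admissible
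error,
\begin{equation}\label{virial}
\Lambda_1=\av{\eps^{-1}(\dv U)_i+F_i\cdot U_i}.
\end{equation}
Here and below a field with index $i$ is evaluated at $x_i$ if $s_i=1$, and is zero
if $s_i=2$.

It remains to prove that the time integral of the right hand side of \eqref{virial}
is $o(1)$. Only Lipschitz bounds on the ingredients of $Z$ will be used, so by
approximation at fixed $\eps$ we may assume that they are $C^1$. Let $U^{(0)}$ and
$U^{(1)}$ be obtained from $U$ by replacing $\zeta$ with $\partial_t\zeta$ and
$\nabla\zeta$. Then
\[
|U|+|U^{(0)}|+|U^{(1)}|\leq C_L\eps\,k_*,\qquad
k_*(x)=\int K(y)\int_0^1D(\tR)(x-sy)\,ds\,dy.
\]
We have $0\leq k_*\leq1$, $|\nabla k_*|\lesssim1/\eps$ and
$\E\|k_*\|^2\lesssim\eps$. Hence $\av{k_*(x_i)}=o(1)$ by \eqref{one}.

Regard $U$ as a function of $(t,x,x_1,\dots,x_N)$, and let
$A_{ij}=-(\partial U/\partial x_j)_i$. By \eqref{harn} and the bound on
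$\nabla\log J_\eps$,
\[
|A_{ij}|\leq C_L\min(p_{ij},\,\eps^{-d}N^{-1}).
\]
Apart from $\zeta$, the field $U$ is invariant under a common translation of $x$ and
of all the particles. Therefore
\[
(\nabla U)_i=\sum_jA_{ij}+U_i^{(1)},\qquad
\frac{dU_i}{dt}=\sum_jA_{ij}(v_i-v_j)+U_i^{(1)}v_i+U_i^{(0)}.
\]
It\^o's formula gives
\[
\frac d{dt}\av{m_iv_i\cdot U_i}=\av{F_i\cdot U_i}
-\frac\gamma{\eps^2}\aav{(v_i-v_j)\cdot(U_i-U_j)}
+\Big\langle m_iv_i\cdot\frac{dU_i}{dt}\Big\rangle.
\]
By \eqref{gauss}, $|\av{m_iv_i\cdot U_i}|\leq C_L\eps^{1/2}$. By \eqref{ibp} and
\eqref{schur}, the friction term is at most $C_L\cD^{1/2}\av{k_*(x_i)}^{1/2}$. The
terms containing $U^{(0)}$ and $U^{(1)}$ are $o(1)$ by \eqref{gauss}. Finally, for
$j\neq i$, \eqref{ibp} gives
\[
\E\big[m_iv_i\cdot A_{ij}(v_i-v_j)\big]=\eps^{-1}\E\operatorname{tr}A_{ij}+\E\big[m_iv_i\cdot A_{ij}Y_{ij}\big].
\]
After averaging, the last terms contribute at most
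$C_L\aav{|v_i||Y_{ij}|}\leq C_L(\eps\cD)^{1/2}$. The first terms contribute
$\eps^{-1}\av{(\dv U)_i}+o(1)$, since $\eps^{-1}A_{ii}$ and
$\eps^{-1}\av{|U_i^{(1)}|}$ are $o(1)$. So the right hand side of \eqref{virial}
equals $\frac d{dt}\av{m_iv_i\cdot U_i}+o(1)$, and the lemma follows.
\end{proof}

\subsection{The viscous term}

Let $w(x)$ be the mean of the $\bar w_i$ over the particles in the cell of $x$, with
$w=0$ on empty cells. On $\T\times\R^d$ define
\[
G(x,z)=\frac{w(x+\eps z)-w(x)}\eps,\qquad
d\pp=\frac{\rho(x)\rho(x+\eps z)}{J_\eps*\rho(x)}\,d\pp_0,\qquad d\pp_0=J(z)\,dx\,dz.
\]
Up to a factor $e^{O(\eps^2)}$, the probability measure $\pp$ gives each pair of cells
the same mass as the weights $p_{ij}/N$. As in \eqref{schur}, $\int|z|^3d\pp\lesssim1$,
and the laws of $x$ and of $x+\eps z$ under $\pp$ are bounded by $C\rho$. If $i$ and
$i'$ lie in the same cell, then $p_{ij}\asymp p_{i'j}$ for all $j$. Hence
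\begin{equation}\label{wb}
\E\int\rho|w|^2\lesssim\cK,\qquad
\E\int|G|^2d\pp+\eps^{-2}\av{|\bar w_i-w(x_i)|^2}\lesssim\cD_u.
\end{equation}
By \eqref{one}, $d\pp/d\pp_0\to1$ in measure. Since both are probability measures,
the expected total variation of $\pp-\pp_0$ is $o(1)$.

\begin{lem}\label{visc}
Let $Z$ be a matrix field, possibly depending on $\eps$, $t$ and $\mathbf{x}$, with
$\|Z\|_{C^{1/2}(\T)}+\|\dv Z\|_{L^\infty}\leq C$. Then
\[
\int_0^T\E\Big|\int G\cdot Z(x)z\,d\pp+\iota\int\rho\,w\cdot\dv Z\Big|\,dt\to0.
\]
\end{lem}

\begin{proof}
In this proof norms and errors include the integration in time and the expectation.
Let $w^A$ be the projection of $w$ on the ball of radius $A\geq1$, and let $G^A$ be
its difference quotient. Then $|G^A|\leq|G|$, and $G^A=G$ outside a set of
$\pp$-measure $O(A^{-2})$. By the bound on third moments, replacing $w$ by $w^A$ in
both terms costs $O(A^{-1/3})$.

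Set $w_L=J_{L\eps}*(\rho w^A)/J_{L\eps}*\rho$ and $y=(w^A-w_L)/\eps$. Then
$|w_L|\leq A$ and $|\nabla w_L|\lesssim A/(L\eps)$. By (H1), the kernels $J_{L\eps}$
and $J_\eps$ are comparable up to a factor $C_L$. Hence
\[
|y(x)|^2+|\nabla w_L(x)|^2\leq\frac{C_L}{J_\eps*\rho(x)}\int|G(x,z)|^2J(z)\rho(x+\eps z)\,dz.
\]
So $\tilde y=y\one_{\rho\geq1/2}$ and $\nabla w_L\one_{\rho\geq1/2}$ are bounded in
$L^2(dx)$ by $C_L$. By \eqref{one}, $\nabla w_L\one_{\rho<1/2}$ is $O(A/L)$ in
$L^1(dx)$.

Let $\mathcal G$ be the set where $\rho(x)$, $\rho(x+\eps z)$ and $J_\eps*\rho(x)$
belong to $[1/2,2]$. Its complement has measure $o(1)$ for both $\pp$ and $\pp_0$. On
$\mathcal G$ the density $d\pp/d\pp_0$ is bounded above and below. The Cauchy-Schwarz
inequality and the third moments therefore give
\[
\int G^A\cdot Zz\,d\pp=\int_{\mathcal G}G^A\cdot Zz\,d\pp_0+o(1).
\]
On $\mathcal G$ we have
\[
G^A=\tilde y(x+\eps z)-\tilde y(x)+\int_0^1\nabla w_L(x+s\eps z)\,z\,ds.
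\]
By the bounds above, the integral of this expression may be extended to
$\T\times\R^d$ with an error $O(A/L)+o(1)$. The terms in $\tilde y$ then give
$\int\tilde y(x)\cdot(Z(x-\eps z)-Z(x))z\,d\pp_0=o(1)$. The last term gives
$\iota\int\nabla w_L:Z+O(A/L)+o(1)$. Finally,
\[
\int\nabla w_L:Z=-\int w_L\cdot\dv Z=-\int\rho\,w^A\cdot\dv Z+o(1).
\]
We let $\eps\to0$, then $L\to\infty$, and then $A\to\infty$.
\end{proof}

\subsection{The relative free energy}

Set $c_i=a/(a-b)$ if $s_i=1$, and $c_i=-b/(a-b)$ if $s_i=2$. With
$[\varrho]=(a-b)(M_1-M_2)$ we have
\begin{equation}\label{mass}
m_i-\varrho(x_i)=[\varrho]\,(c_i-\chi(x_i)).
\end{equation}
The cell density of the $c_i$ is $(a\rho_1-b\rho_2)/(a-b)$. Its difference from
$c\rho$ is bounded by $C\rho$, and is $o(1)$ in expected $L^1$ norm by \eqref{comp}.
The cells which meet $\Gamma$ carry expected mass $o(1)$ by \eqref{one}. Let $\phi$ be
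a deterministic field, uniformly continuous on either side of $\Gamma$. Using also
\eqref{wb} and the Cauchy-Schwarz inequality we get, up to errors $o(1)$,
\begin{equation}\label{repl}
\begin{gathered}
\av{\phi(x_i)}=\int\phi,\qquad\av{c_i\phi(x_i)}=\E\int c\phi,\qquad
\av{w_i\cdot\phi(x_i)}=\E\int\rho\,w\cdot\phi,\\
\av{(c_i-\chi(x_i))\,w_i\cdot\phi(x_i)}=\E\int(c-\chi)\rho\,w\cdot\phi.
\end{gathered}
\end{equation}
The first two errors are uniform in time. We now define
\[
\cR=\cH_0+\cK+\av{c_i\psi(x_i)-Q(x_i)}+\int(Q+\vartheta^+),\qquad
\cV=\E\int|c-\chi|\,|\vartheta|.
\]
By \eqref{apriori} and \eqref{repl}, uniformly in time,
\begin{equation}\label{coerc}
\cR\geq\cK+\cX+\cV-o(1).
\end{equation}
Note that $\int\chi\dv\xi=-|\Gamma|$. Hence, whenever the first two limits in
Definition~\ref{def} hold,
\begin{equation}\label{equiv}
\cR=\cH-\frac12\int\varrho|u|^2-\sigma|\Gamma|+o(1).
\end{equation}
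In particular $\cR(0)\to0$.

We compute the evolution of $\cR$ from \eqref{ent} and It\^o's formula. The integral
$\int\vartheta^+$ is constant. The terms which are linear in $w_i$ combine, by
\eqref{geo} and \eqref{mass}, into
\[
-m_iD_tu+c_i\nabla\psi-\nabla Q=-\nu\Delta u+(c_i-\chi)\,\mathbf{z},\qquad
\mathbf{z}:=\nabla\psi-[\varrho]D_tu.
\]
We obtain $\cR(t)\leq\cR(0)+\int_0^t(T_1+\dots+T_5)$, where all fields are evaluated
at $x_i$ and
\begin{align*}
T_1&=-\av{m_iw_i\cdot Sw_i},\\
T_2&=-\cD+\gamma\eps^{-2}\aav{(v_i-v_j)\cdot u_{ij}}-\nu\av{w_i\cdot\Delta u},\\
T_3&=-\av{F_i\cdot u}-\sigma\av{c_i\dv\Xi},\\
T_4&=\av{(c_i-\chi)\,w_i\cdot\mathbf{z}},\qquad T_5=\int D_tQ-\av{D_tQ}.
\end{align*}
By \eqref{repl}, $T_5=o(1)$.

\emph{The kinetic stress.} Inside $\aav{m_iw_i\cdot S(x_i)w_i}$ we write one factor as
$w_i=(v_i-v_j)-u_{ij}+w_j$. Since $\operatorname{tr}S=0$, \eqref{ibp} shows that the
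first part is $O((\eps\cD)^{1/2})$. The second part is $O(\eps^{1/2})$. The third is
$(\eps N)^{-1}\E[y\cdot\mathbf{A}y]$, where $y_i=(\eps m_i)^{1/2}w_i$ and
$\mathbf{A}_{ij}=p_{ij}(m_i/m_j)^{1/2}S(x_i)$. The matrix $\mathbf{A}$ has zero trace.
By \eqref{schur}, its operator norm is bounded and its squared Hilbert-Schmidt norm is
$O(\eps^{-d})$. For a standard Gaussian $y$ and a small fixed $\delta>0$ we thus have
$\log\E\exp(\pm\delta\,y\cdot\mathbf{A}y)\lesssim\eps^{-d}$. The variational inequality
for the entropy bounds the third part by $C\cK+C\eps^{-d-1}/N$. Hence
\[
T_1\leq C\cK+o(1).
\]

\emph{Friction.} By \eqref{ibp}, the first two terms of $T_2$ add up to
\[
-\cD_u-\gamma\eps^{-2}\aav{(\bar w_i-\bar w_j)\cdot u_{ij}}.
\]
We pass to cell averages. Then we replace $(u(x+\eps z)-u(x))/\eps$ by
$\nabla u(x)z$, with an error $O(\eps^{1/2})$ in $L^2(\pp)$. The expression becomes
$-\cD_u-\gamma\E\int G\cdot\nabla u\,z\,d\pp+o(1)$. Lemma~\ref{visc} with $Z=\nabla u$,
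together with \eqref{repl} and $\nu=\gamma\iota$, gives
\[
T_2=-\cD_u+o(1).
\]

\emph{Capillarity.} The kernel $\nabla J_\eps(x-y)\cdot(u(x)-u(y))$ has gradient
$O(J_\eps/\eps)$. Hence $-\av{F_i\cdot u}=\cS+O(\eps)$. By \eqref{repl} and
\eqref{S3}, $|T_3+\Lambda|\leq C\cX+o(1)$. Lemma~\ref{loceq} now yields
\[
\int_0^tT_3\leq C\int_0^t\cX+CL^{-1/7}+o(1).
\]

\emph{The phase error.} Let $y=(1-\Delta)^{-1}[(c-\chi)\mathbf{z}]$. The source is
bounded, so $Z=\nabla y$ is allowed in Lemma~\ref{visc}. By \eqref{trace},
$\E\|y\|_{H^1}^2\lesssim\cV$. From \eqref{repl}, Lemma~\ref{visc}, \eqref{wb} and the
convergence of $\pp$ to $\pp_0$ we get
\begin{align*}
T_4&=\E\int\rho\,w\cdot y+\iota^{-1}\E\int G\cdot\nabla y\,z\,d\pp+o(1)\\
&\leq C(\cK+\cD_u)^{1/2}(\cV+o(1))^{1/2}+o(1)\leq\cD_u+C(\cK+\cV)+o(1).
\end{align*}

Collecting these estimates, and using \eqref{coerc} and $\cX\geq-o(1)$, we arrive at
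\[
\cR(t)\leq C\int_0^t\cR+CL^{-1/7}+o(1).
\]
The constant $C$ does not depend on $L$. We apply Gronwall's lemma, let $\eps\to0$,
and then let $L\to\infty$. It follows that $\cR$, $\cK$, $\cX$ and $\cV$ tend to zero
uniformly on $[0,T]$.

The convergence of $\cV$ implies $\E\|c-\chi\|_{L^1}\to0$. With \eqref{comp} this
gives the first limit in Definition~\ref{def}. The variational inequality for the
entropy gives
\[
\E\Big|\frac1N\sum_im_iw_i\phi(x_i)\Big|\lesssim\Big(\cK+\frac1{\eps N}\Big)^{1/2},
\]
whence the second limit. The third one follows from \eqref{equiv}. This proves
Theorem~\ref{thm1}.

\section{Proof of Theorem \ref{thm2}}

We use Proposition~\ref{static} in case (CH) with
$(\rho_1,\rho_2)=(\varphi,-\varphi)$, so that $\mu_1=-\mu_2=\eps\mu/2$. By \eqref{ei},
$\cF_\eps$ and $\mathsf{m}\int_0^T\|\nabla\mu\|^2$ are bounded. Let $w=v-u$ and
$\tilde c=(1+\varphi)/2$. By \eqref{comp} and the bound on $\varphi$ in $L^4$, we have
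$\|\tilde c-c\|=o(1)$. Define $\cV$ as before, and let
\[
\cR=\tfrac12\|w\|^2+\cF_\eps+\int(\tilde c\,\psi+\vartheta^+)
=\tfrac12\|w\|^2+\cX+\cV+o(1).
\]
The assumptions give $\cR(0)\to0$.

We test the momentum equation with $u$ and the phase equation with $\psi$, both of
which are Lipschitz. The local part of $\mu$ does no work on the solenoidal field $u$,
so $\int\varphi\,u\cdot\nabla\mu=\cS$. Using \eqref{ei} and \eqref{geo} we find, for
almost every $t$,
\begin{align*}
\cR(t)+\nu\int_0^t\|\nabla w\|^2\leq\cR(0)+\int_0^t\Big(&\cS-\sigma\int\tilde c\dv\Xi-\int w\cdot Sw\\
&+\int(\tilde c-\chi)\,w\cdot\nabla\psi-\frac{\mathsf{m}}2\int\nabla\mu\cdot\nabla\psi\Big).
\end{align*}
The last term contributes $O(\mathsf{m}^{1/2})$, and the third is at most $C\|w\|^2$.
By \eqref{trace}, the fourth is at most $\nu\|\nabla w\|^2+C(\|w\|^2+\cV)+o(1)$. By
\eqref{S3}, the sum of the first two is at most $|\Lambda|+C\cX+o(1)$.

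To estimate $\Lambda$ we write $\mu_s=(\mu_s-K*\mu_s)+K*\mu_s$. We have
$\|\mu_s-K*\mu_s\|\lesssim L\eps^2\|\nabla\mu\|$ and
$\|g_s(\rho_s)\|\lesssim\eps^{1/2}$. So the first part contributes
$O(L(\eps^3/\mathsf{m})^{1/2})=o(1)$ after integration in time. The second part is at
most
\begin{equation}\label{last}
C\eps^{-1}\sum_s\int|\mu_s|\,K*D(\rho_s).
\end{equation}
Let $\hat\mu_s$ and $\hat R_s$ be the fields $\mu_s$ and $R_s$ of the projected pair
$(\hat\rho_1,\hat\rho_2)$. By \eqref{trunc} and \eqref{comp}, the quantity $\cX$ of
this pair is at most $\cX+o(1)$. Moreover
$\hat\mu_s^2\lesssim H(\hat\rho_s|\hat R_s)$. Since $h$ is a quartic polynomial with
$h''>0$,
\[
|h'(r)-h'(\hat r)|+|r-\hat r|\lesssim H(r|\hat r)^{1/2}+H(r|\hat r),
\]
and this controls $\mu_s-\hat\mu_s$. We apply \eqref{S1} to both pairs and use
\eqref{S2}, recalling that $K*D\leq1$. It follows that \eqref{last} is at most
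$C\cX+CL^{-1/7}+o(1)$.

We have reached again $\cR(t)\leq C\int_0^t\cR+CL^{-1/7}+o(1)$, with $C$ independent
of $L$. Therefore $\|w\|$, $\cV$ and $\cX$ tend to zero in $L^\infty(0,T)$. Then
$c\to\chi$ in $L^\infty(0,T;L^1(\T))$, which gives the convergence of $\varphi$.
Finally $\cF_\eps=\cX-\sigma\int c\dv\xi\to\sigma|\Gamma|$, and Theorem~\ref{thm2} is
proved.

\end{document}
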